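\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Qbar}{\overline{\mathbb Q}}
\newcommand*{\Aff}{\mathbb A}
\newcommand*{\Prj}{\mathbb P}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclareMathOperator{\Spec}{Spec}

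\begin{document}
\title{Stably rational irrational varieties in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{stably rational variety; ruled variety; Zariski cancellation
  problem; specialisation; purely transcendental extension}

\begin{abstract}
  A variety is stably rational if its product with some projective
  space is rational.  We construct stably rational complex varieties
  that are not rational, and not even ruled, in each dimension
  \(n\ge3\).  More generally, we show that any complex variety of
  dimension \(m\ge1\) is stably birational to continuum many pairwise
  non-birational, non-ruled varieties of each dimension \(n\ge m+2\).
  We pass to a limit of such varieties to get a countable field~\(K\)
  such that \(K(x)\) is isomorphic to \(K(x,y)\), but not to~\(K\).
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

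\section{Introduction}
\label{sec:intro}

The subject of this article is Zariski's cancellation problem for
function fields.  It asks whether two varieties of the same dimension
are birational if they become birational after taking the product with
a projective space.  Its best known case asks whether a stably
rational variety is rational.  Over the complex numbers, this is so in
dimensions one and two by the theorems of L\"uroth and Castelnuovo.
It is also true that cancellation holds for varieties that are not
uniruled (see~\cite{Nagata}).

Beauville, Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer~\cite{BCSS} found the first counterexamples.  These
are surfaces over suitable non-closed fields and threefolds
over~\(\C\).  Their threefolds~\(Y\) are irrational, whereas
\(Y\times\Prj^3\) is rational.  Shepherd-Barron~\cite{SB} later found
that a factor~\(\Prj^2\) suffices in such examples.  More recently,
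certain special smooth cubics have been shown to be stably rational
(see the discussion in~\cite{BBPZ}).

This leaves the problem whether stably rational, irrational complex
varieties exist in all dimensions \(n\ge3\).  I know of no earlier
examples in arbitrarily large dimension.  Products with projective
spaces are of no use here because they soon become rational.  The
irrationality proof in~\cite{BCSS} uses the intermediate Jacobian as
in~\cite{CG}, which is a tool for threefolds.  And unramified
cohomology and the decomposition of the diagonal, which do work in all
dimensions, are stable invariants.  So they cannot tell a stably
rational variety from a rational one.

We are going to solve this problem.  Our varieties are not only
irrational, they are not ruled, that is, not birational to any
product \(V\times\Prj^1\).  Furthermore, the phenomenon is not special
to rational varieties: it occurs in every stable birational class.

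The construction is short.  The threefold~\(Y\) comes with a function
\(u\colon Y\to\Aff^1\) whose generic fibre is stably rational.
Let~\(W\) be any variety and let~\(h\) be a non-constant rational
function on it.  We consider the level sets of the function~\(h/u\) on
\(W\times Y\).  A general level set is fibred over~\(W\), and its
generic fibre is a base change of the generic fibre of~\(u\).  So it
is stably birational to~\(W\), no matter what~\(h\) is.  The level set
at~\(0\), however, contains \(Z\times Y\) for each component~\(Z\) of
the zero divisor of~\(h\).  We choose~\(h\) so that~\(Z\) is not
uniruled.  Then the factor~\(Z\) contributes no variable that could
stabilise~\(Y\), and \(Z\times Y\) is not ruled.  This passes to the
very general level set.

The last step is Matsusaka's theorem that ruledness
specialises~\cite{Matsusaka}.  It rests on a result of
Abhyankar~\cite{Abhyankar}, and Koll\'ar~\cite{Kollar:hypersurfaces}
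used it to find irrational Fano hypersurfaces.  Reducible special
fibres are also the source of the obstructions in
\cites{KT,NO}.  What is new here is the choice of the degeneration,
which preserves stable rationality and carries the obstruction from
dimension three to any higher dimension.

\smallskip

We now describe the individual sections.  In
Section~\ref{sec:ruled}, we collect the facts about ruled varieties
that we need.  We prove the specialisation theorem in a form that also
distinguishes different fibres of a family.  In
Section~\ref{sec:threefold}, we recall the threefold
from~\cite{BCSS}.  This is the only deep input about rationality.

Section~\ref{sec:main} contains the main result,
Theorem~\ref{the:main}.  It says that the stable birational class of a
complex variety of dimension \(m\ge1\) contains continuum many
birational classes of non-ruled varieties in each dimension
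\(n\ge m+2\).  The bound \(m+2\) cannot be improved.  We also write
down an equation for a stably rational, irrational variety of any
dimension \(n\ge3\).  Our method has two limitations.  It needs a
transcendental parameter, so that it gives no examples over~\(\Qbar\).
And all our examples are stabilised by~\(\Prj^3\), so that we do not
decide whether arbitrarily large projective spaces may be needed.

Finally, in Section~\ref{sec:infinite}, we let the dimension go to
infinity.  For an abelian group~\(A\), the isomorphisms among the
groups \(A\oplus\Z^n\) may behave strangely (see~\cite{Rickard}).
Nevertheless, \(A\oplus\Z\cong A\oplus\Z^2\) implies
\(A\cong A\oplus\Z\) by the cancellation theorem of Cohn~\cite{Cohn}
and Walker~\cite{Walker}.  We show that the analogous statement for
purely transcendental field extensions is false.

\section{Ruled varieties and their specialisations}
\label{sec:ruled}

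All fields have characteristic zero.  A \emph{variety} over a
field~\(F\) is a separated, geometrically integral \(F\)-scheme of
finite type.  We write \(F(X)\) for the function field of~\(X\) and
\(X_{F'}\) for its base change to an extension~\(F'\) of~\(F\).  We
write \(X\sim X'\) if \(X\) and~\(X'\) are birational over their
common ground field.  The letter~\(s\) always denotes an element that
is transcendental over the field to which it is adjoined.

\begin{definition}
  \label{def:ruled}
  A variety~\(X\) over~\(F\) is \emph{ruled} if
  \(X\sim V\times\Prj^1\) for some variety~\(V\).  Equivalently,
  \(F(X)=E(s)\) for an intermediate field~\(E\).

  A variety~\(Z\) over an algebraically closed field~\(k\) is
  \emph{uniruled} if there are a finitely generated extension~\(E\)
  of~\(k\) and a \(k\)-embedding \(k(Z)\to E(s)\) whose image is not
  contained in~\(E\).
\end{definition}

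A rational variety of positive dimension is ruled.  A ruled variety
remains ruled after any extension of the ground field.  A point is not
uniruled, and neither is a smooth projective variety with ample
canonical class (see \cite[Section~IV.1]{Kollar:book}).

\begin{lemma}
  \label{lem:descent}
  Let \(X\) and~\(X'\) be varieties over~\(F\) and let
  \(\Omega\supseteq F\) be an algebraically closed field.
  If~\(X_\Omega\) is ruled, then so is~\(X_{F'}\) for some finite
  extension~\(F'\) of~\(F\).  If \(X_\Omega\sim X'_\Omega\), then
  \(X_{F'}\sim X'_{F'}\) for some finite extension~\(F'\) of~\(F\).
\end{lemma}

\begin{proof}
  Assume that~\(X_\Omega\) is ruled.  Then there are a variety~\(V\)
  over~\(\Omega\) and an isomorphism between non-empty open subsets
  \(U\subseteq X_\Omega\) and \(U'\subseteq V\times\Prj^1\).  All this
  data has a model over a finitely generated \(F\)-subalgebra
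  \(A\subseteq\Omega\).  After inverting a non-zero element of~\(A\),
  the model of~\(V\) has geometrically integral fibres and the model
  of~\(U\) has non-empty fibres.  Take the fibres at a closed point of
  \(\Spec A\).  Its residue field~\(F'\) is finite over~\(F\),
  and~\(X_{F'}\) is ruled.  The same argument with~\(X'_\Omega\)
  instead of \(V\times\Prj^1\) proves the second statement.
\end{proof}

The next lemma is a variant of the classical cancellation argument for
non-uniruled varieties.

\begin{lemma}
  \label{lem:product}
  Let \(Y\) and~\(Z\) be varieties over an algebraically closed
  field~\(k\).  If~\(Y\) is not ruled and~\(Z\) is not uniruled, then
  \(Z\times Y\) is not ruled.
\end{lemma}

\begin{proof}
  Assume \(k(Z\times Y)=E(s)\) with \(k\subseteq E\).  The field~\(E\)
  is finitely generated over~\(k\) because \(E(s)\) is.  Since~\(Z\)
  is not uniruled, the subfield \(k(Z)\) is contained in~\(E\).  This
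  says that the variety~\(Y_{k(Z)}\) is ruled over \(k(Z)\).  Then it
  is ruled over an algebraic closure of \(k(Z)\).  Since~\(k\) has no
  proper finite extensions, Lemma~\ref{lem:descent} implies that~\(Y\)
  is ruled.  This is a contradiction.
\end{proof}

Abhyankar proved that a divisor which is exceptional over a smooth
variety is ruled.  We use this in the following form.

\begin{theorem}[\cite{Abhyankar}; see also {\cite[Theorem~VI.1.2]{Kollar:book}}]
  \label{the:Abhyankar}
  Let \(N\) and~\(N'\) be smooth varieties over an algebraically
  closed field, with~\(N'\) projective.  Identify their function
  fields through a birational map.  Let \(D\subseteq N\) be a prime
  divisor that is not ruled.  Then there is a prime divisor
  \(D'\subseteq N'\) with \(\mathcal O_{N,D}=\mathcal O_{N',D'}\).  In
  particular, \(D\sim D'\).
\end{theorem}

Let \(k\subseteq\Omega\) be algebraically closed fields and let
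\(t\in\Omega\setminus k\).  Then~\(t\) is transcendental over~\(k\).
So we may identify \(k(t)\) with the function field of~\(\Aff^1_k\).
For a morphism \(f\colon M\to\Aff^1_k\), let~\(M_t\) be the base change
of the generic fibre of~\(f\) along \(k(t)\subseteq\Omega\).  This is
the fibre of~\(M_\Omega\) at the point~\(t\).  The first part of the
following proposition is a case of Matsusaka's
theorem~\cite{Matsusaka}.  We include its proof because we need the
same argument for the second part.

\begin{proposition}
  \label{pro:specialise}
  Let~\(M\) be a variety over~\(k\) and let \(f\colon M\to\Aff^1_k\)
  be a smooth morphism with geometrically integral generic fibre.  Let
  \(t\in\Omega\setminus k\).
  \begin{enumerate}
  \item \label{en:specialise_1}%
    If \(f^{-1}(0)\) has a component that is not ruled, then~\(M_t\)
    is not ruled.
  \item \label{en:specialise_2}%
    If \(f^{-1}(0)\) has two components that are not ruled,
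    then~\(M_t\) is not birational to~\(X_\Omega\) for any
    variety~\(X\) over~\(k\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  Assume that~\(M_t\) is ruled or that \(M_t\sim X_\Omega\).  By
  Lemma~\ref{lem:descent}, the generic fibre of~\(f\) has the same
  property over a finite extension~\(F'\) of \(k(t)\).  Let~\(C\) be
  the smooth projective curve over~\(k\) with function field~\(F'\).
  It comes with a surjective morphism \(C\to\Prj^1\).  Let
  \(C^0\subseteq C\) be the preimage of~\(\Aff^1\) and let
  \(c\in C^0\) be a point over~\(0\).  Let
  \[
    N\defeq M\times_{\Aff^1} C^0.
  \]
  This is smooth over~\(C^0\) with integral generic fibre.  So it is a
  smooth variety over~\(k\).  Its fibre over~\(c\) is \(f^{-1}(0)\).
  Thus the components of \(f^{-1}(0)\) are prime divisors in~\(N\)
  on which a local parameter at~\(c\) vanishes.

  In the situation of~\ref{en:specialise_1}, we have \(k(N)=E(s)\)
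  with \(F'\subseteq E\).  Resolution of singularities gives a smooth
  projective variety~\(V\) over~\(k\) with function field~\(E\) such
  that the inclusion \(F'\subseteq E\) comes from a morphism
  \(V\to C\).  Then~\(N\) is birational to \(V\times\Prj^1\)
  over~\(C\).  Let~\(D\) be a component of \(f^{-1}(0)\) that is not
  ruled.  Theorem~\ref{the:Abhyankar} gives a prime divisor~\(D'\) in
  \(V\times\Prj^1\) with the same local ring.  A local parameter
  at~\(c\) vanishes on~\(D'\).  So~\(D'\) is a component of the fibre
  of \(V\times\Prj^1\to C\) over~\(c\).  Any such component has the
  form \(V_0\times\Prj^1\).  Then \(D\sim D'\) is ruled, which is a
  contradiction.

  In the situation of~\ref{en:specialise_2}, we may take~\(X\) smooth
  and projective.  Then~\(N\) is birational to \(X\times C\)
  over~\(C\).  The only prime divisor in \(X\times C\) over~\(c\) is
  \(X\times\{c\}\).  By Theorem~\ref{the:Abhyankar}, both non-ruled
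  components of \(f^{-1}(0)\) have the same local ring as
  \(X\times\{c\}\).  This is impossible because different prime
  divisors in the separated scheme~\(N\) have different local rings.
\end{proof}

\section{A threefold with a stably rational fibration}
\label{sec:threefold}

Define two polynomials with integer coefficients by
\begin{equation}
  \label{eq:polynomials}
  P(x,u)\defeq 2x^3+3u^2x^2+u^4+1,\qquad
  \Delta(u)\defeq (u^4+1)(u^6+u^4+1).
\end{equation}
Let \(Y\subseteq\Aff^4\) be the threefold over~\(\Qbar\) with
coordinates \(u,x,y,z\) and the equation
\begin{equation}
  \label{eq:threefold}
  y^2+\Delta(u)z^2=P(x,u).
\end{equation}
Let~\(S\) be the generic fibre of \(u\colon Y\to\Aff^1\).  This is a
surface over the field \(\Qbar(u)\).  The threefold~\(Y\) is the
explicit example in~\cite{BCSS}.  We need the following two results
from that article.

\begin{theorem}[\cite{BCSS}]
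  \label{the:BCSS}
  \leavevmode
  \begin{enumerate}
  \item \label{en:BCSS_1}%
    Let~\(F\) be a field and let \(Q\in F[x]\) be a monic, irreducible
    cubic polynomial whose discriminant~\(a\) is not a square
    in~\(F\).  The product of~\(\Prj^3\) and the surface
    \(y^2-az^2=Q(x)\) is rational over~\(F\).
  \item \label{en:BCSS_2}%
    The complex threefold~\(Y_\C\) is not rational.
  \end{enumerate}
\end{theorem}

\begin{lemma}
  \label{lem:seed}
  There is a birational equivalence \(S\times\Prj^3\sim\Prj^5\) over
  \(\Qbar(u)\).  The threefold~\(Y_k\) is not ruled for any
  algebraically closed field \(k\supseteq\Qbar\).
\end{lemma}

\begin{proof}
  A root of~\(P\) in \(\Qbar(u)\) would be a polynomial~\(x\) in~\(u\)
  with \(x^2(2x+3u^2)=-(u^4+1)\).  Since \(u^4+1\) has no multiple
  zeros, \(x\) would be constant, and then the two sides have
  different degrees.  So~\(P\) is irreducible over \(\Qbar(u)\).  Its
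  discriminant is \(-108\Delta\).  This is not a square because the
  zeros of \(u^4+1\) are simple zeros of~\(\Delta\).  All constants
  are squares in \(\Qbar(u)\).  Therefore, rescaling \(y\) and~\(z\)
  turns~\(S\) into the surface in
  Theorem~\ref{the:BCSS}\ref{en:BCSS_1} for \(Q=P/2\).  This proves
  the first statement.  It follows that \(Y\times\Prj^3\) is rational.

  Assume that~\(Y_k\) is ruled.  Then so is~\(Y\) by
  Lemma~\ref{lem:descent}.  Hence \(Y_\C\sim V\times\Prj^1\) for a
  complex surface~\(V\).  This surface is dominated by the rational
  variety \(Y_\C\times\Prj^3\).  So it is rational by Castelnuovo's
  Theorem.  Then~\(Y_\C\) is rational, contrary to
  Theorem~\ref{the:BCSS}\ref{en:BCSS_2}.
\end{proof}

Lemma~\ref{lem:seed} contains all that we are going to use about
\(S\) and~\(Y\).  It is important that its first statement holds over
\(\Qbar(u)\) because this makes it stable under base change.

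\section{Non-ruled varieties in a given stable birational class}
\label{sec:main}

\subsection{Pulling back the fibration}

Let \(\Qbar\subseteq k\subseteq\Omega\) be algebraically closed
fields.  Let~\(W\) be a smooth variety over~\(k\) and let
\(h\in k(W)\) be non-constant.  We write \(\Omega(W)\) for the
function field of~\(W_\Omega\).

\begin{definition}
  \label{def:X}
  Let \(t\in\Omega\) be non-zero.  Embed \(\Qbar(u)\) into
  \(\Omega(W)\) by \(u\mapsto h/t\).  Let \(X(W,h,t)\) be a smooth
  projective variety over~\(\Omega\) whose function field is that of
  the resulting surface~\(S_{\Omega(W)}\).
\end{definition}

The variety \(X(W,h,t)\) has dimension \(\dim W+2\) and is unique up
to birational equivalence.  It is a model of the hypersurface
\[
  y^2+\Delta(h/t)z^2=P(x,h/t)
\]
in \(W_\Omega\times\Aff^3\).

\begin{lemma}
  \label{lem:stable}
  There is a birational equivalence
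  \(X(W,h,t)\times\Prj^3\sim W_\Omega\times\Prj^5\).
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:seed} and base change, the function field of
  \(S_{\Omega(W)}\times\Prj^3\) is purely transcendental of degree
  five over \(\Omega(W)\).
\end{proof}

\begin{proposition}
  \label{pro:not_ruled}
  Let \(t\in\Omega\setminus k\).
  \begin{enumerate}
  \item \label{en:not_ruled_1}%
    If~\(h\) has a simple zero along a prime divisor in~\(W\) that is
    not uniruled, then \(X(W,h,t)\) is not ruled.
  \item \label{en:not_ruled_2}%
    If there are two such prime divisors, then \(X(W,h,t)\) is not
    birational to~\(X_\Omega\) for any variety~\(X\) over~\(k\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  Define the rational function \(f\defeq h/u\) on \(W\times Y_k\).
  Let~\(M\) be the open subset of the smooth locus of \(W\times Y_k\)
  where~\(f\) is regular and~\(\mathrm df\) does not vanish.  Then
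  \(f\colon M\to\Aff^1_k\) is a smooth morphism.

  First we identify its generic fibre.  The field \(k(M)\) is the
  function field of the base change of~\(S\) to \(k(W)(u)\).  We have
  \(k(W)(u)=k(W)(f)\) and \(u=h/f\), and \(k(W)(f)\) is the function
  field of~\(W_{k(f)}\).  Both \(S\) and~\(W\) are geometrically
  integral.  Hence \(k(M)\) is a regular extension of \(k(f)\).  So
  the generic fibre of~\(f\) is geometrically integral.  Extending
  scalars along \(k(f)\to\Omega\), \(f\mapsto t\), replaces \(k(W)(f)\)
  by \(\Omega(W)\) and~\(u\) by~\(h/t\).  Thus \(M_t\sim X(W,h,t)\).

  Now let \(Z\subseteq W\) be a prime divisor that is not uniruled and
  along which~\(h\) has a simple zero.  The function~\(u\) is
  invertible at the generic point of \(Z\times Y_k\).  So~\(f\) has a
  simple zero along \(Z\times Y_k\).  Near a general point of this
  divisor, both the divisor and \(W\times Y_k\) are smooth, and~\(f\)
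  is a local equation for the divisor.  Hence such a point belongs
  to~\(M\).  Therefore, \(M\cap(Z\times Y_k)\) is a component of
  \(f^{-1}(0)\) that is birational to \(Z\times Y_k\).  It is not
  ruled by Lemmas \ref{lem:product} and~\ref{lem:seed}.  Different
  divisors~\(Z\) give different components.  So both statements follow
  from Proposition~\ref{pro:specialise}.
\end{proof}

\subsection{Complex varieties}

\begin{theorem}
  \label{the:main}
  Let~\(W_0\) be a complex variety of dimension \(m\ge1\) and let
  \(n\ge m+2\).  There are continuum many pairwise non-birational
  smooth projective complex varieties~\(X\) of dimension~\(n\) that
  are not ruled and satisfy
  \[
    X\times\Prj^3\sim W_0\times\Prj^{n-m+3}.
  \]
\end{theorem}

\begin{proof}
  There are a countable algebraically closed field \(k\subseteq\C\)
  and a smooth projective variety~\(W\) over~\(k\) with
  \(W_\C\sim W_0\times\Prj^{n-m-2}\).  It has dimension \(n-2\ge1\).
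  We choose two different prime divisors \(Z_1,Z_2\subseteq W\) as
  follows.  If~\(W\) is a curve, take two points.  Otherwise, choose a
  very ample divisor~\(H\) such that \(K_W+H\) is ample, and take two
  general members of~\(\lvert H\rvert\).  These are smooth and
  irreducible by Bertini's Theorem, and their canonical classes are
  ample by adjunction.  In both cases, \(Z_1\) and~\(Z_2\) are not
  uniruled, and this remains so over any larger algebraically closed
  field.  The approximation theorem for valuations gives
  \(h\in k(W)\) with simple zeros along \(Z_1\) and~\(Z_2\).

  Let~\(B\) be a transcendence basis of~\(\C\) over~\(k\).  It has the
  cardinality of the continuum.  Let \(X_t\defeq X(W,h,t)\) for
  \(t\in B\).  These varieties have dimension~\(n\) and satisfy the
  asserted birational equivalence by Lemma~\ref{lem:stable}.  They are
  not ruled by Proposition~\ref{pro:not_ruled}\ref{en:not_ruled_1}.

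  Let \(t,t'\in B\) be different and let \(k'\subseteq\C\) be the
  algebraic closure of \(k(t')\).  By construction, \(X_{t'}\) is
  birational to the base change of a variety over~\(k'\).  Since
  \(t\notin k'\), we may apply
  Proposition~\ref{pro:not_ruled}\ref{en:not_ruled_2} to~\(W_{k'}\),
  with~\(k'\) instead of~\(k\).  It shows that~\(X_t\) is not
  birational to~\(X_{t'}\).
\end{proof}

\begin{corollary}
  \label{cor:Zariski}
  For each \(n\ge3\), there are continuum many pairwise non-birational
  smooth projective complex varieties~\(X\) of dimension~\(n\) such
  that \(X\times\Prj^3\) is rational and~\(X\) is not ruled.  In
  particular, these varieties are stably rational and not rational.
\end{corollary}

\begin{proof}
  Take \(W_0=\Prj^1\) in Theorem~\ref{the:main}.
\end{proof}

\begin{corollary}
  There are irrational complex varieties of arbitrarily large
  dimension whose product with~\(\Prj^1\) is rational.
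\end{corollary}

\begin{proof}
  Let~\(X\) be as in Corollary~\ref{cor:Zariski} and let~\(\ell\) be
  minimal such that \(X\times\Prj^\ell\) is rational.  Then
  \(\ell\ge1\), and \(X\times\Prj^{\ell-1}\) has the required
  properties.
\end{proof}

\begin{example}
  \label{exa:explicit}
  Let \(n\ge3\), \(k=\Qbar\), \(W=\Prj^{n-2}\) and
  \(h=1+w_1^n+\dotsb+w_{n-2}^n\) in affine coordinates.  The zero
  divisor of~\(h\) is the Fermat hypersurface of degree~\(n\).  It
  consists of three points if \(n=3\).  Otherwise, it is smooth and
  irreducible with ample canonical class.  Take \(t=1/\pi\).  We find
  that the complex hypersurface in~\(\Aff^{n+1}\) with coordinates
  \(w_1,\dotsc,w_{n-2},x,y,z\) and the equation
  \[
    y^2+(u^4+1)(u^6+u^4+1)z^2=2x^3+3u^2x^2+u^4+1,
  \]
  where \(u\) abbreviates \(\pi\cdot(1+w_1^n+\dotsb+w_{n-2}^n)\), is
  stably rational and not ruled.  Any other transcendental number may
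  replace~\(\pi\).
\end{example}

\begin{remark}
  The bound \(n\ge m+2\) in Theorem~\ref{the:main} is optimal for
  each~\(m\).  Indeed, assume that~\(W_0\) is not uniruled,
  \(\dim X=m+1\) and \(X\times\Prj^a\sim W_0\times\Prj^b\).  Applying
  Definition~\ref{def:ruled} \(a\)~times shows that
  \(\C(W_0)\subseteq\C(X)\).  So \(\C(X)\) is an intermediate field of
  transcendence degree one in a purely transcendental extension of
  \(\C(W_0)\).  Then \(X\sim W_0\times\Prj^1\) by the generalised
  L\"uroth Theorem.
\end{remark}

\section{A field of infinite transcendence degree}
\label{sec:infinite}

We are going to apply the construction above to an infinite
dimensional base that does not change when we adjoin a variable.

Let~\(\Omega\) be an algebraic closure of the rational function field
\(\Q(t)\).  For \(n\ge0\), let
\(L_n\defeq\Omega(a_1,\dotsc,a_n,b_n)\) be a rational function field
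in \(n+1\) variables.  We embed \(L_{n-1}\) into~\(L_n\) by fixing
\(\Omega\) and \(a_1,\dotsc,a_{n-1}\) and putting
\begin{equation}
  \label{eq:recursion}
  b_{n-1}=a_n^7+b_n^7.
\end{equation}
Let \(L\defeq\bigcup_{n\ge0} L_n\).  This is the function field of the
space of infinite paths for the correspondence from~\(\Aff^1\) to
itself defined by~\eqref{eq:recursion}.  Deleting the first~\(n\)
steps of a path corresponds to the subfield
\[
  T_n\defeq\bigcup_{m\ge n}\Omega(a_{n+1},\dotsc,a_m,b_m)\subseteq L.
\]
The elements \(a_1,\dotsc,a_n\) are algebraically independent
over~\(T_n\), and \(L=T_n(a_1,\dotsc,a_n)\).  Shifting all indices
by~\(1\) is an isomorphism \(L\cong T_1\).  Since \(L=T_1(a_1)\), this
gives
\begin{equation}
  \label{eq:absorb}
  L\cong L(s).
\end{equation}

For a field~\(E\) and \(g\in E(s)\), let \(\deg g\) be the degree
of~\(g\) as a map from~\(\Prj^1_E\) to itself.  So \(\deg g=0\) if and
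only if \(g\in E\).  We have \(\deg(g^j)=j\deg g\) for \(j\ge1\), and
the degree of a quotient is at most the sum of the degrees.  The
following estimate is of the type of the Mason--Stothers Theorem.

\begin{lemma}
  \label{lem:degree}
  Let \(a,b,c\in E(s)\) satisfy \(c=a^7+b^7\), \(b\neq0\) and
  \(c\neq0\).  Then \(\deg c\ge2\deg b\).  If \(c\in E\), then
  \(a,b\in E\).
\end{lemma}

\begin{proof}
  Let \(\varrho\defeq a/b\) and \(e\defeq\deg\varrho\).  Then
  \(c=b^7(1+\varrho^7)\).  If \(e=0\), this gives \(\deg c=7\deg b\).
  Assume \(e\ge1\).  By the Riemann--Hurwitz formula, there are at
  least \(7e-(2e-2)>5e\) geometric points of~\(\Prj^1\) where
  \(\varrho^7=-1\).  Each of them is a zero of~\(c\) or a pole
  of~\(b\).  Thus \(5e\le\deg c+\deg b\).  The equation
  \(b^7=c/(1+\varrho^7)\) gives \(7\deg b\le\deg c+7e\).  Together,
  these imply
  \[
    35\deg b\le5\deg c+35e\le12\deg c+7\deg b.
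  \]
  Hence \(\deg c\ge\frac73\deg b\).  If \(c\in E\), it follows that
  \(b\in E\).  Then \(a^7\in E\), and so \(a\in E\).
\end{proof}

\begin{lemma}
  \label{lem:tail}
  If \(L\) is a subfield of \(E(s)\) for a field~\(E\), then
  \(T_n\subseteq E\) for some \(n\ge1\).
\end{lemma}

\begin{proof}
  Elements of~\(\Omega\) have roots of all orders.  So they have
  degree zero and belong to~\(E\).  Lemma~\ref{lem:degree} gives
  \(\deg b_n\le2^{-n}\deg b_0\).  Hence \(b_n\in E\) for some
  \(n\ge1\).  Then the last statement of that lemma shows by induction
  that \(a_m,b_m\in E\) for all \(m>n\).
\end{proof}

Embed \(\Qbar(u)\) into~\(L\) by \(u\mapsto(b_0-1)/t\).  Let~\(K_0\) be
the function field of the resulting surface~\(S_L\).  This is a
countable field.

\begin{theorem}
  \label{the:infinite}
  The field~\(K_0\) is not of the form \(E(s)\) for any
  subfield~\(E\).  Nevertheless, the rational function fields
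  \(K_0(s_1,s_2,s_3)\) and \(K_0(s_1,s_2,s_3,s_4)\) are isomorphic.
\end{theorem}

\begin{proof}
  Lemma~\ref{lem:seed} gives
  \(K_0(s_1,s_2,s_3)\cong L(s_1,\dotsc,s_5)\).  So both rational
  function fields in the statement are isomorphic to~\(L\)
  by~\eqref{eq:absorb}.

  Assume \(K_0=E(s)\).  Lemma~\ref{lem:tail} gives \(n\ge1\) with
  \(T_n\subseteq E\).  Let~\(\Omega'\) be an algebraic closure
  of~\(T_n\) and let \(k\subseteq\Omega'\) be the algebraic closure of
  \(\Q(b_n)\).  The elements \(t\) and~\(b_n\) are algebraically
  independent over~\(\Q\), so that \(t\in\Omega'\setminus k\).  Let
  \(W\defeq\Aff^n_k\) with coordinates \(a_1,\dotsc,a_n\).  The
  recursion~\eqref{eq:recursion} expresses each~\(b_j\) for
  \(0\le j\le n\) as a non-zero polynomial in \(a_{j+1},\dotsc,a_n\)
  with coefficients in~\(k\).  Let \(h\defeq b_0-1\in k(W)\).  Since
  \(L=T_n(a_1,\dotsc,a_n)\), the field~\(K_0\) is the function field
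  of a variety over~\(T_n\) whose base change to~\(\Omega'\) is
  birational to \(X(W,h,t)\).  This variety is ruled because
  \(T_n\subseteq E\).  So \(X(W,h,t)\) is ruled.

  Let~\(Z\) be a component of the zero set of \(h=a_1^7+b_1^7-1\).
  The polynomial \(b_1^7-1\) is non-zero and does not involve~\(a_1\).
  Hence~\(h\) is coprime to \(\partial h/\partial a_1=7a_1^6\).
  So~\(h\) has a simple zero along~\(Z\).  Since~\(h\) is monic
  in~\(a_1\), the projection from~\(Z\) to the affine space with
  coordinates \(a_2,\dotsc,a_n\) is finite and hence dominant.
  Therefore, \(b_1,\dotsc,b_n\) are non-zero in \(k(Z)\), and
  \(b_0=1\) there.  Now let \(k(Z)\subseteq E'(s)\) for an
  extension~\(E'\) of~\(k\).  Starting with \(b_0=1\in E'\),
  Lemma~\ref{lem:degree} shows by induction that \(a_j,b_j\in E'\) for
  \(j=1,\dotsc,n\).  Then \(k(Z)\subseteq E'\).  So~\(Z\) is not
  uniruled.  Now Proposition~\ref{pro:not_ruled}\ref{en:not_ruled_1},
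  with~\(\Omega'\) instead of~\(\Omega\), says that \(X(W,h,t)\) is
  not ruled.  This is a contradiction.
\end{proof}

\begin{corollary}
  There is a countable field~\(K\) with \(K(x)\cong K(x,y)\) and
  \(K\not\cong K(x)\).
\end{corollary}

\begin{proof}
  Let \(j\ge0\) be minimal with
  \(K_0(s_1,\dotsc,s_j)\cong K_0(s_1,\dotsc,s_{j+1})\).  Then
  \(1\le j\le3\) by Theorem~\ref{the:infinite}.  Take
  \(K\defeq K_0(s_1,\dotsc,s_{j-1})\).
\end{proof}

\end{document}
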